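\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Exam}[The]{Example}
\newtheorem{Qst}[The]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\imu}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}

\title{Non-convex patchworking and symplectic complete intersections}
\author{Claude}
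\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the convexity hypothesis in Viro's patchworking theorem is
unnecessary in the symplectic category, in every dimension. A hypersurface
or complete intersection glued along an arbitrary subdivision of its Newton
polytope is ambient isotopic to a symplectic, pseudoholomorphic submanifold
of a toric manifold. The isotopy preserves the toric strata, commutes with
conjugation when the pieces are real, and keeps any isolated singularities
of the pieces. Itenberg and Shustin had obtained pseudoholomorphic
realizations for curves in the projective plane and in rational ruled
surfaces, and almost complex structures in higher dimensions. We also
prove that the symplectic isotopy class is unchanged by cellwise convex
refinement. In particular, a triangulation joined to a convex one by flips
gives a hypersurface symplectically isotopic to an algebraic one.
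\end{abstract}

\maketitle

\section*{Introduction}

Viro's patchworking assembles a real algebraic hypersurface from pieces
indexed by the cells of a subdivided Newton polytope \cite{Viro}. It is
the main source of examples in Hilbert's sixteenth problem, and it was
extended to complete intersections by Sturmfels \cite{Sturmfels} and Bihan
\cite{Bihan}. The pieces fit together for any subdivision. The proof that
the result is algebraic, however, requires the subdivision to be
\emph{convex}, that is, induced by a height function.

Itenberg and Shustin asked what can be said about the glued object when
convexity is dropped \cite{IS03}. They showed that a patchworked
hypersurface of $\C P^n$ can be smoothed and carries an almost complex
structure. For curves in $\C P^2$ and in rational ruled surfaces they
proved more: the patchwork is realized by a real pseudoholomorphic curve,
even when the pieces are singular \cite{IS02}. Bertrand and Brugall\'e used
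this to produce curves whose position relative to a ruling cannot be
realized algebraically \cite{BB}. In higher dimensions, Brugall\'e,
L\'opez de Medrano and Rau extended Betti number bounds to non-convex
unimodular triangulations \cite{BLR}. To our knowledge it has remained
open whether a non-convex patchwork in dimension $n\ge3$ can be made
symplectic. An almost complex structure does not decide this, and the
localized models of Mikhalkin \cite{Mikhalkin} and Abouzaid
\cite{Abouzaid} are built from a height function.

We answer this affirmatively. Let $X$ be a symplectic toric manifold whose
fan refines the normal fans of $k$ Newton polytopes. Glue a complete
intersection $Z_0\subset X$ from non-degenerate pieces along any mixed
subdivision. Theorem~\ref{main} gives an ambient isotopy carrying $Z_0$ to
a symplectic submanifold $Z$, together with a compatible almost complex
structure for which $Z$ and all toric submanifolds are complex. For real
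pieces everything respects conjugation, so the real patchwork becomes the
real part of $Z$. Pieces over full-dimensional cells may be singular, and
their singularities survive with the same analytic type.

The reason is easiest to see for a triangulation with signs
$\lambda_m=\pm1$ at its vertices. Let $\rho_m$ be the piecewise affine
function equal to one at the vertex $m$ and to zero at the others. In
action-angle coordinates the patchwork is the zero set of
\[
 f(x,\theta)=\sum_m\lambda_m\rho_m(x)e^{\imu\langle m,\theta\rangle},
\]
and over every simplex one finds
\[
 \{\Re f,\Im f\}=1\qquad\text{along }f=0 .
\]
Only the $x$-derivatives of $f$ jump between simplices, and the bracket is
linear in them. It therefore stays positive when $f$ is averaged in $x$,
however the simplices are arranged. For general cells and several
equations we replace this identity by a monotonicity inequality
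(Lemma~\ref{monotone}). That inequality survives both averaging and a
cutoff near the toric boundary (Proposition~\ref{smoothing}), and it also
produces the isotopy.

We test symplecticity by positivity of the Poisson matrix of the
equations, as Rabelo and Seade do for mixed complete intersections with
radial factors \cite[\S3.2]{RS}. The derivative bound of
Lemma~\ref{lipschitz} is the classical uniform bound for weighted least
squares \cite{Stewart,BT}. The isotopy is constructed in the manner of
Whitehead's transverse fields \cite{Whitehead}.

Finally we compare $Z$ with algebraic complete intersections. Its
symplectic isotopy class depends only on the subdivision, and is unchanged
when the cells are refined by a height function
(Proposition~\ref{invariance}). For ample Newton polytopes, every
subdivision joined to the trivial one by such refinements and their
inverses gives the algebraic class (Theorem~\ref{comparison}).
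Restrictions on Lagrangian submanifolds then apply to the real patchwork
(Corollary~\ref{lagrangian}). We do not know whether every subdivision
gives the algebraic class.

\section{Patchworks in toric manifolds}\label{s1}

\subsection{Definitions}

Fix $1\le k\le n$ and nonempty finite sets $A_1,\dots,A_k\subset\Z^n$.
Let $A$ be their disjoint union. For $a\in A$ write $m_a\in\Z^n$ for the
corresponding point and $i(a)$ for the index of its block. If $B\subset A$
meets every block, put
\[
 B_i=B\cap A_i,\qquad \Delta_B=\conv B_1+\dots+\conv B_k .
\]
Let $\Delta_B^\circ$ be the relative interior of $\Delta_B$, let $E_B$ be
the linear space parallel to it, and put $\Delta=\Delta_A$. For
$u\in\R^n$, let $B^u\subset B$ consist of the points at which
$\langle u,\cdot\rangle$ is minimal within their block of $B$.

\begin{Def}
A \emph{mixed subdivision} is a family $\cS$ of such subsets, called
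cells, which is closed under $B\mapsto B^u$ and for which the sets
$\Delta_B^\circ$, $B\in\cS$, form a partition of $\Delta$.
\end{Def}

No height function is assumed. For $k=1$, every face-to-face subdivision
of a lattice polytope into lattice polytopes is an example, each polytope
being replaced by its set of lattice points.

Given coefficients $\lambda\in\C^A$, the \emph{piece} over $B$ is the system
\[
 F^B=(F^B_1,\dots,F^B_k),\qquad F_i^B(z)=\sum_{a\in B_i}\lambda_az^{m_a}.
\]
A \emph{singular point} of this piece is a zero in $(\C^*)^n$ at which
$dF^B$ has rank less than $k$. We call $\lambda$ \emph{non-degenerate} if
no piece has a singular point. We call it \emph{peripherally
non-degenerate} if this holds for the cells with $\dim\Delta_B<n$.

For $\xi\in\R^n$ put $\rho^B_a(\xi)=0$ if $a\notin B$, and
\begin{equation}\label{weights}
 \rho_a^B(\xi)=\frac{e^{\langle m_a,\xi\rangle}}
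 {\sum_{b\in B_{i(a)}}e^{\langle m_b,\xi\rangle}}\quad(a\in B),
 \qquad \mu_B(\xi)=\sum_a\rho_a^B(\xi)\,m_a .
\end{equation}
Both depend only on the orthogonal projection of $\xi$ to $E_B$.

\begin{Lem}\label{moment}
The map $\mu_B:E_B\to\Delta_B^\circ$ is a diffeomorphism. The map
$\rho:\Delta\to[0,1]^A$ defined by $\rho\circ\mu_B=\rho^B$ for all
$B\in\cS$ is continuous.
\end{Lem}

\begin{proof}
The map $\mu_B$ is the moment map of the points
$m_{a_1}+\dots+m_{a_k}$, indexed by $B_1\times\dots\times B_k$. The first
assertion is therefore classical, as is the fact that the closure of
$\rho^B(\R^n)$ is the union of the sets $\rho^{B^u}(\R^n)$; see
\cite[Chapter 4]{Fulton}. Thus $\bigcup_{B\in\cS}\rho^B(\R^n)$ is compact.
The map $p\mapsto\sum p_am_a$ is a continuous bijection from this set onto
$\Delta$, and $\rho$ is its inverse.
\end{proof}

\subsection{The ambient manifold}

Let $Q\subset\R^n$ be a Delzant polytope whose normal fan refines that of
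$\Delta$. After dilating and translating $Q$, which only rescales the
symplectic form below, we may write $Q=\Delta+P$ for a polytope $P\ni0$.
When $\Delta$ is itself Delzant we may take $Q=\Delta$.

Put $T=\R^n/2\pi\Z^n$. For a face $G$ of $Q$, let $T_G\subset T$ be the
subtorus generated by the normals of the facets containing $G$. The toric
manifold $X$ is obtained from $Q\times T$ by dividing by $T_G$ over the
relative interior $G^\circ$ of each face. It carries
\[
 \omega=\sum_jdx_j\wedge d\theta_j,\qquad \conj(x,\theta)=(x,-\theta).
\]
The part of $X$ over $G$ is the \emph{toric submanifold} $X_G$.

For $x\in Q$, let $r(x)$ be the point of $\Delta\cap(x-P)$ closest to $x$.
The map $r:Q\to\Delta$ is the identity on $\Delta$.

\begin{Lem}\label{retraction}
The map $r$ is Lipschitz. If $\langle u,\cdot\rangle$ is minimal on $Q$ at
$x$, it is minimal on $\Delta$ at $r(x)$. If $r(x)$ and $r(x)+v$ lie in the
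same open face of $\Delta$, then $x$ and $x+v$ lie in the same open face of
$Q$, and $r(x+v)=r(x)+v$. If $r(x)$ is interior to $\Delta$ in $\R^n$,
then $r(x)=x$.
\end{Lem}

\begin{proof}
The vector $p=x-r(x)$ is the point of least norm of the polytope
$P\cap(x-\Delta)$. This polytope varies continuously with $x\in Q$, so
$r$ is continuous. If $p$ and $r(x)$ lie in the relative interiors of
faces $P'$ and $\Delta'$, then $p$ is the point of least norm of
$\operatorname{aff}P'\cap(x-\operatorname{aff}\Delta')$, which is an
affine function of $x$. A continuous selection of finitely many affine
maps on a convex set is Lipschitz.

A linear function is minimal on $Q$ at $r(x)+p$ exactly when it is minimal
on $\Delta$ at $r(x)$ and on $P$ at $p$. This gives both assertions about
faces. The polytopes $P\cap(x-\Delta)$ and $P\cap(x+v-\Delta)$ agree near
$p$, so $p$ has least norm in both. If $r(x)$ is interior, then $p$ has
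least norm in $P$, and hence $p=0$.
\end{proof}

Put $w=\rho\circ r$, and define $f:Q\times T\to\C^k$ by
\begin{equation}\label{fdef}
 f_i(x,\theta)=\sum_{a\in A_i}\lambda_aw_a(x)e^{\imu\langle m_a,\theta\rangle}.
\end{equation}
If $r(x)=\mu_B(\xi)$ and $z=e^{\xi+\imu\theta}$, then
\begin{equation}\label{piece}
 f_i(x,\theta)=F_i^B(z)\Big/\sum_{b\in B_i}|z^{m_b}| .
\end{equation}

For a face $G$ of $Q$, let $A^G$ be the intersection of the sets $A^u$ over
the inner normals $u$ of the facets containing $G$, with $A^Q=A$. By
Lemma~\ref{retraction} and the identity $r=\sum w_am_a$,
\begin{equation}\label{support}
 w_a=0\ \text{ on } G\qquad\text{whenever } a\notin A^G .
\end{equation}
Choose points $m^i\in A^G_i$. The functions
$e^{-\imu\langle m^i,\theta\rangle}f_i$ then descend to $X$ near any point
over $G^\circ$. Different choices differ by the unitary transition
functions of the toric line bundle $L_i$ associated with $\conv A_i$. Thus
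$f$ defines a continuous section of $L_1\oplus\dots\oplus L_k$.

\begin{Def}
The \emph{patchwork} $Z_0\subset X$ is the zero set of $f$. For real
$\lambda$, the \emph{real patchwork} is its set of $\conj$-fixed points.
\end{Def}

By \eqref{piece}, when $Q=\Delta$ the patchwork is the union of the charts
$\{(\mu_B(\Log z),\Arg z):F^B(z)=0\}$. For $k=1$ and a dilated standard
simplex, it is the C-hypersurface of \cite{IS03}. It is not smooth in
general.

\section{Monotone weights}\label{s2}

From now on $C$ denotes constants depending only on $A$, $Q$ and a bound
for $|\lambda|$.

\subsection{Estimates on the cells}

\begin{Lem}\label{lipschitz}
The functions $w_a$ have a Lipschitz constant $L\ge1$ depending only on
$A$ and $Q$.
\end{Lem}

\begin{proof}
Fix a cell $B$, and consider the matrix with columns
$(e_{i(a)},m_a)\in\R^{k+n}$, $a\in B$. Let $M$ consist of a maximal set of
independent rows. For $y\in\Delta_B^\circ$ put
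$D=\operatorname{diag}(\rho_a(y))_{a\in B}$. By \eqref{weights}, the
derivatives of $\log\rho$ lie in the row space of $M$. Moreover $M\rho$ is
a subvector of $(1,\dots,1,y)$. Hence
\[
 d\rho=DM^{\mathsf T}(MDM^{\mathsf T})^{-1}\,M\,d\rho,
 \qquad |M\,d\rho|\le|dy| .
\]
Cramer's rule and the Cauchy--Binet formula give
\[
 DM^{\mathsf T}(MDM^{\mathsf T})^{-1}
 =\frac{\sum_I\det(D_I)\det(M_I)^2\;\iota_IM_I^{-1}}
        {\sum_I\det(D_I)\det(M_I)^2}.
\]
Here $I$ runs over the bases among the columns, and
$\iota_I:\R^I\to\R^B$ is the inclusion. This is a convex combination of
finitely many fixed matrices, so $d\rho$ is bounded in terms of $A$. The
sets $\Delta_B^\circ$ cut any segment of $\Delta$ into finitely many
intervals. Since $\rho$ is continuous, it is Lipschitz. Now compose with
$r$.
\end{proof}

For $x\in Q$ and $t\in\R^A$ put
\begin{equation}\label{alpha}
 y_i(x)=\sum_{a\in A_i}w_a(x)m_a,\qquad
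 \alpha_t(x)=\sum_at_aw_a(x)\bigl(m_a-y_{i(a)}(x)\bigr).
\end{equation}
If $r(x)\in\Delta_B^\circ$, we call $x-r(x)+\Delta_B^\circ$ the
\emph{slice} through $x$. By Lemma~\ref{retraction} it lies in one open
face of $Q$, and $r$ translates it onto $\Delta_B^\circ$. Thus $w$ is
smooth along the slice, and $\alpha_t(x)\in E_B$ is tangent to it. Put
$\kappa=(1+\sum_i(\diam A_i)^2)^{-1}$.

\begin{Lem}\label{monotone}
At every $x\in Q$, the derivatives in the direction $\alpha_t=\alpha_t(x)$
satisfy
\[
 \sum_at_a\,\partial_{\alpha_t}w_a\ge\kappa|\alpha_t|^2,
 \qquad |\partial_{\alpha_t}w_a|\le C|t|\,w_a .
\]
\end{Lem}

\begin{proof}
The differential of $\mu_B$ is the positive definite operator
\[
 \Gamma=\sum_aw_a(m_a-y_{i(a)})(m_a-y_{i(a)})^{\mathsf T}
\]
on $E_B$, and $\|\Gamma\|\le\kappa^{-1}$. By \eqref{weights}, the gradient
of $w_a$ along the slice is $\nabla w_a=w_a\Gamma^{-1}(m_a-y_{i(a)})$.
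Therefore $\sum t_a\nabla w_a=\Gamma^{-1}\alpha_t$, and the first sum
equals $\langle\Gamma^{-1}\alpha_t,\alpha_t\rangle\ge\kappa|\alpha_t|^2$.
By the symmetry of $\Gamma$,
\[
 \partial_{\alpha_t}w_a
 =w_a\Bigl\langle m_a-y_{i(a)},\sum_bt_b\nabla w_b\Bigr\rangle ,
\]
and Lemma~\ref{lipschitz} gives the second inequality.
\end{proof}

\subsection{Smooth approximations}

\begin{Def}\label{approx}
A smooth map $\tilde w:Q\to\R^A$ is an \emph{$\eps$-approximation} of $w$ if:
\begin{enumerate}
\item for each facet $G$ and each $a\notin A^G$, the function $\tilde w_a$
vanishes near $G$;
\item $|\tilde w_a-w_a|\le\eps$ and $|\nabla\tilde w_a|\le2L$ for all $a$;
\item $\sum_at_a\partial_{\alpha_t}\tilde w_a\ge\kappa|\alpha_t|^2-\eps|t|^2$
on $Q$, for all $t\in\R^A$.
\end{enumerate}
\end{Def}

In (3) the vector $\alpha_t$ is still defined by $w$. The
$\eps$-approximations therefore form a convex set. Let $\Omega$ be the
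union of the sets $\Delta_B^\circ$ of dimension $n$. On $\Omega$ the map
$r$ is the identity and $w$ is smooth.

\begin{Prop}\label{smoothing}
For every $\eps>0$ there is an $\eps$-approximation of $w$. It can be
chosen equal to $w$ on a prescribed compact subset of $\Omega$.
\end{Prop}

\begin{proof}
Let $\varphi\ge0$ be a smooth function of integral one, supported in the
interior of $Q$. For small $\delta>0$ put
\[
 g_a=\max(w_a-2L\delta\diam Q,\,0),\qquad
 v_a(x)=\int_Qg_a\bigl((1-\delta)x+\delta x'\bigr)\varphi(x')\,dx' .
\]
The functions $v_a$ are smooth, with $|\nabla v_a|\le L$ and
$|v_a-w_a|\le C\delta$. If $w_a$ vanishes on a facet, then $v_a$ vanishes
within distance $\delta\diam Q$ of it. By \eqref{support} this gives (1).

At almost every point of $Q$ all the $w_a$ and $g_a$ are differentiable.
There, either $\nabla g_a=\nabla w_a$, or else $\nabla g_a=0$ and
$w_a\le C\delta$. The two inequalities of Lemma~\ref{monotone} give, for
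almost every $x''\in Q$,
\[
 \Bigl\langle\sum_at_a\nabla g_a(x''),\,\alpha_t(x'')\Bigr\rangle
 \ge\kappa|\alpha_t(x'')|^2-C\delta|t|^2 .
\]
For $x''=(1-\delta)x+\delta x'$ we have
$|\alpha_t(x'')-\alpha_t(x)|\le C\delta|t|$. Since the gradients are
bounded, the inequality still holds with $\alpha_t(x)$ in place of
$\alpha_t(x'')$, after increasing $C$. Integrating in $x'$ gives (3) for
$v$, with error $C\delta|t|^2$.

Finally let $\chi:Q\to[0,1]$ be smooth, compactly supported in $\Omega$,
and equal to one on the prescribed set. Put $\tilde w=\chi w+(1-\chi)v$.
Its gradient differs from a convex combination of $\nabla w$ and
$\nabla v$ by $(w-v)\nabla\chi$, which tends to zero uniformly with
$\delta$. All three conditions hold for small $\delta$.
\end{proof}

\section{Symplectic realization}\label{s3}

Throughout this section $\lambda$ is peripherally non-degenerate. For an
$\eps$-approximation $\tilde w$, define $\tilde f$ by \eqref{fdef} with
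$\tilde w$ in place of $w$.

\subsection{The Poisson criterion}

Write $\langle c',c\rangle=\sum c'_i\bar c_i$ on $\C^k$. For a map $g$
into $\C^k$ and $c\in\C^k$, put $\ell_c=\Re\langle dg,c\rangle$. Let $\pi$
be the Poisson pairing of covectors. In the coordinates $(x,\theta)$ it is
$\pi(\ell,\ell')=\ell^x\cdot\ell'^{\,\theta}-\ell^\theta\cdot\ell'^{\,x}$.

\begin{Lem}\label{poisson}
Suppose that at some point $\pi(\ell_c,\ell_{\imu c})>0$ for all $c\ne0$.
Then $dg$ is onto and its kernel is symplectic. Moreover $dg$ carries the
symplectic orientation of $(\ker dg)^\omega$ to the complex orientation of
$\C^k$.
\end{Lem}

\begin{proof}
The skew form $\pi(\ell_c,\ell_{c'})$ on $\C^k$ tames multiplication by
$\imu$. It is therefore non-degenerate and induces the complex
orientation. So $c\mapsto\ell_c$ is injective, and $\pi$ is non-degenerate
on its image, which is the annihilator of $\ker dg$. Hence $\ker dg$ is
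symplectic, and the skew form is the image under $dg$ of the Poisson
tensor of $(\ker dg)^\omega$.
\end{proof}

For $p=(x,\theta)\in Q\times T$ and $c\in\C^k$, put
\[
 t_a(p,c)=\Re\bigl(\bar c_{i(a)}\lambda_ae^{\imu\langle m_a,\theta\rangle}\bigr),
 \qquad \alpha(p,c)=\alpha_{t(p,c)}(x),\qquad
 V_pc=\bigl(\alpha(p,c),-\alpha(p,\imu c)\bigr).
\]
The map $V_p:\C^k\to\R^n\times\R^n$ is real linear and depends on $p$ in a
Lipschitz way.

\begin{Lem}\label{rank}
At a zero $p$ of $f$, the map $V_p$ fails to be injective exactly when the
point $z$ of \eqref{piece} is a singular point of $F^B$. These points $p$
form a finite subset $\Sigma$ of $\Omega\times T$.
\end{Lem}

\begin{proof}
When $f(p)=0$, the terms containing $y_i$ in \eqref{alpha} cancel, and
\[
 \alpha(p,c)+\imu\,\alpha(p,\imu c)
 =\sum_i\frac{\bar c_i}{\sum_{b\in B_i}|z^{m_b}|}
   \Bigl(z_j\frac{\partial F^B_i}{\partial z_j}\Bigr)_{j=1}^n .
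\]
This proves the first assertion. The set $\Sigma$ is thus compact. It lies
in $\Omega\times T$ by peripheral non-degeneracy and
Lemma~\ref{retraction}. Its part over each cell is a compact algebraic
subset of $(\C^*)^n$, and hence is finite.
\end{proof}

\begin{Lem}\label{estimates}
For $g=\tilde f$, at every $p\in Q\times T$,
\begin{align}
 \ell_c(V_pc)&\ge\kappa|V_pc|^2-C(|f(p)|+\eps)|c|^2,\label{mono}\\
 \pi(\ell_c,\ell_{\imu c})&\ge\kappa|V_pc|^2-C(|f(p)|+\eps)|c|^2.\label{bracket}
\end{align}
Inequality \eqref{mono} also holds for $g=f$, with $x$-derivatives taken
along the slices.
\end{Lem}

\begin{proof}
We have $\Re\langle\tilde f,c\rangle=\sum t_a(p,c)\tilde w_a$ and
$\nabla_\theta t_a(p,c)=-t_a(p,\imu c)m_a$. Also
$\sum_{a\in A_i}t_a(p,c)w_a=\Re(\bar c_if_i)$. Definition~\ref{approx}
therefore gives
\begin{gather*}
 |\ell_c^x|\le C|c|,\qquad
 \ell_c^x\cdot\alpha(p,c)\ge\kappa|\alpha(p,c)|^2-C\eps|c|^2,\\
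 |\ell_c^\theta+\alpha(p,\imu c)|\le C(|f(p)|+\eps)|c| .
\end{gather*}
Up to the allowed error, the left side of \eqref{mono} is
$\ell^x_c\cdot\alpha(p,c)+|\alpha(p,\imu c)|^2$. That of \eqref{bracket}
is $\ell^x_c\cdot\alpha(p,c)+\ell^x_{\imu c}\cdot\alpha(p,\imu c)$. Both
inequalities follow, since $\kappa\le1$. For $f$ use Lemma~\ref{monotone}.
\end{proof}

Fix an open set $\Omega_0$, with compact closure in $\Omega$, such that
$\Sigma\subset\Omega_0\times T$. If $\Sigma$ is empty take
$\Omega_0=\emptyset$. We only use approximations equal to $w$ on
$\Omega_0$. Put $K=(Q\setminus\Omega_0)\times T$. By Lemma~\ref{rank} and
compactness, there is $\eta>0$ such that the open set
\[
 N=\{p\in Q\times T:\ |V_pc|>\eta|c|\text{ for all }c\ne0\}
\]
contains $K\cap f^{-1}(0)$.

On $\Omega\times T$, let $J_0$ be the complex structure for which the
coordinate $z$ of \eqref{piece} is holomorphic. There
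$\omega=\sum\Gamma_{jl}\,d\xi_l\wedge d\theta_j$ with $\Gamma$ symmetric
and positive definite, so $J_0$ is compatible with $\omega$.

\begin{Prop}\label{symplectic}
The map $\tilde f$ defines a smooth section of $L_1\oplus\dots\oplus L_k$.
Its zero set $Z$ is $T_G$-invariant near each point of $X$ over $G^\circ$.
If $\eps$ is small, then $Z\setminus\Sigma$ is a symplectic submanifold of
codimension $2k$, transverse to every $X_G$.
\end{Prop}

\begin{proof}
Consider a point over $G^\circ$. After an integral affine change of
coordinates, $x=(x',x'')$, the polytope is locally $\{x''_j\ge0\}$, and
$G=\{x''=0\}$. Then $x'$, $\theta'$ and
$\zeta_j=\sqrt{2x''_j}\,e^{\imu\theta''_j}$ are symplectic coordinates on
$X$. By Definition~\ref{approx}(1), only terms with $a\in A^G$ occur near
the point. The local representatives
$e^{-\imu\langle m^i,\theta\rangle}\tilde f_i$ are thus smooth functions of
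$x'$, $\theta'$ and $x''_j=|\zeta_j|^2/2$. This proves smoothness and
invariance.

At $\zeta=0$ the differentials of these functions vanish in the
$\zeta$-directions. Their Poisson brackets on $X$, on $X_G$ and on
$Q\times T$ therefore coincide, since each reduces to the
$(x',\theta')$-part. At a zero of $\tilde f$, the unimodular factors only
change $c$ by a unitary map.

At a zero $p\in K$ of $\tilde f$ we have $|f(p)|\le C\eps$. For small
$\eps$ this forces $p\in N$, and the right side of \eqref{bracket} is at
least $(\kappa\eta^2-C\eps)|c|^2$. Apply Lemma~\ref{poisson} on $X$ and on
$X_G$. Over $\Omega_0$, the set $Z\setminus\Sigma$ is a $J_0$-complex
submanifold.
\end{proof}

\subsection{The ambient isotopy}

\begin{Prop}\label{isotopy}
For small $\eps$ there is an isotopy of homeomorphisms $\Phi_\tau$ of $X$,
$0\le\tau\le1$, with $\Phi_0=\operatorname{id}$ and $\Phi_1(Z_0)=Z$. It
preserves every $X_G$ and is the identity over $\Omega_0$. If $\lambda$ is
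real, it commutes with $\conj$.
\end{Prop}

\begin{proof}
We work on $Q\times T$ with its flat metric. Put
$\bar t_i=\sum_{a\in A_i}t_aw_a$. Then
\[
 r(x)+\alpha_t(x)=\sum_aw_a(1+t_a-\bar t_{i(a)})\,m_a .
\]
If all $|t_a|<1/2$, these coefficients have the same support as $w(x)$,
are nonnegative, and sum to one on each block. So there is $s_0>0$,
independent of $p$, such that $p+V_pc$ lies over the same slice as $p$
whenever $|c|\le s_0$.

For $0<s\le s_0$ put $K_s=K\cap\{|f|\le s\}$ and $N_s=N\cap\{|f|<2s\}$.
For small $s$ the compact set $K_s$ lies in the open set $N_s$. Let
$\psi:[0,\infty)\to[0,1]$ be smooth, equal to one on $[0,1/2]$ and to zero
on $[1,\infty)$. Define
\[
 g_\tau=f+\tau\,\psi(|f|/s)\,(\tilde f-f).
\]
Then $g_\tau=f$ outside $K_s$. Once $|\tilde f-f|<s/2$, the maps $g_1$ and
$\tilde f$ have the same zeros.

Let $p\in N_s$ and $q=p+V_pc$ with $|c|\le s$. Then $|f(q)|\le Cs$ and
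$\|V_q-V_p\|\le Cs$. Apply \eqref{mono} at $q$ to both $f$ and $\tilde f$.
Their derivatives along the slice are bounded, so for $b\in\C^k$
\[
 \Re\langle(dg_\tau)_q(V_pb),b\rangle
 \ge\bigl(\kappa\eta^2-C(s+\eps+\eps/s)\bigr)|b|^2 .
\]
Fix $s$ small and then take $\eps$ small. Put $\gamma=\kappa\eta^2/2$.
Integration along a segment gives
\begin{equation}\label{strong}
 \Re\langle g_\tau(p+V_pc)-g_\tau(p+V_pc'),\,c-c'\rangle\ge\gamma|c-c'|^2
\end{equation}
for $p\in N_s$ and $|c|,|c'|\le s$. Since $|g_\tau(p)-f(p)|\le C\eps$,
inequality \eqref{strong} and Brouwer's theorem show that
\[
 g_\tau(p+V_pc)=f(p)
\]
has a unique solution $c=c_\tau(p)$ with $|c|\le s$. It is continuous in
$(p,\tau)$ and satisfies $|c|\le C\eps/\gamma$. It vanishes when $\tau=0$
or $p\notin K_s$. Extend it by zero outside $N_s$, and put
$\Phi_\tau(p)=p+V_pc_\tau(p)$. Then $g_\tau\circ\Phi_\tau=f$ everywhere.

Suppose that $\Phi_\tau(p)=\Phi_\tau(p')$. Then $f(p)=f(p')$ and
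$|p-p'|=O(\eps)$. If neither point lies in $K_s$, they are equal.
Otherwise both lie in $N_s$, for small $\eps$. Put $c=c_\tau(p)$,
$c'=c_\tau(p')$ and $p''=p+V_p(c-c')$. Then
\[
 |p'-p''|=|(V_p-V_{p'})c'|=O(\eps)\,|p-p'| .
\]
By \eqref{strong} with $\tau=0$,
\[
 \gamma|c-c'|\le|f(p'')-f(p)|=|f(p'')-f(p')|=O(\eps)\,|p-p'| .
\]
Together these give $|p-p'|\le|p-p''|+|p''-p'|=O(\eps)|p-p'|$. Hence
$p=p'$ for small $\eps$, and $\Phi_\tau$ is injective.

The map $\Phi_\tau$ preserves each $G^\circ\times T$, because slices lie in
open faces. On this set, translation by $\theta'\in T_G$ multiplies both
$f$ and $\tilde f$ by one diagonal unitary matrix $U$, and
$V_{p+\theta'}(Uc)=V_pc$. By uniqueness of $c_\tau$, the map $\Phi_\tau$
commutes with $T_G$ there. It therefore descends to a continuous injection
of the closed connected manifold $X$ into itself. By invariance of domain
this is a homeomorphism. The identity $g_1\circ\Phi_1=f$ gives
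$\Phi_1(Z_0)=Z$.

If $\lambda$ is real, then $g_\tau\circ\conj=\bar g_\tau$ and
$V_{\conj p}\,\bar c=\conj_*V_pc$. Uniqueness again gives equivariance.
\end{proof}

\subsection{Patchworking without convexity}

\begin{The}[Symplectic patchworking]\label{main}
Let $\cS$ be any mixed subdivision, and let $\lambda$ be peripherally
non-degenerate. Let $\Sigma\subset X$ be the finite set of singular points
of the pieces. There are an isotopy of homeomorphisms $\Phi_\tau$ of $X$,
starting at the identity, and an $\omega$-compatible almost complex
structure $J$, such that $Z=\Phi_1(Z_0)$ has the following properties.
\begin{enumerate}
\item $Z\setminus\Sigma$ is a smooth, symplectic and $J$-complex
submanifold of real codimension $2k$.
\item Every toric submanifold is $J$-complex, is preserved by $\Phi_\tau$,
and is transverse to $Z\setminus\Sigma$.
\item Near $\Sigma$, the isotopy is the identity, $J$ is integrable, and
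$Z$ is given in holomorphic coordinates by the equations $F^B=0$.
\item If $\lambda$ is real, then $\conj$ commutes with $\Phi_\tau$ and is
$J$-antiholomorphic. Thus $\Phi_1$ carries the real patchwork onto the real
part of $Z$.
\end{enumerate}
If $\lambda$ is non-degenerate, then $Z$ is a closed symplectic
submanifold, Poincar\'e dual to $c_1(L_1)\cdots c_1(L_k)$.
\end{The}

\begin{proof}
Take $Z$ and $\Phi_\tau$ from Propositions~\ref{smoothing},
\ref{symplectic} and~\ref{isotopy}. When $\Sigma$ is empty, the section
$\tilde f$ is transverse to zero. By Lemma~\ref{poisson} it induces the
symplectic orientation on $Z$, which gives the homology class.

It remains to construct $J$. Call a Riemannian metric \emph{adapted} if
$TY$ is orthogonal to $(TY)^\omega$ along $Y$, for $Y=Z\setminus\Sigma$ and
for each $Y=X_G$. This condition is preserved by partitions of unity. Over
$\Omega_0$, the K\"ahler metric of $J_0$ is adapted.

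Any other point lies over some $G^\circ$. Choose a small $T_G$-invariant
neighborhood on which $Z$ is smooth and invariant. Choose a metric there
satisfying the condition for $Z$, and average it over $T_G$. Each toric
submanifold meeting the neighborhood is the fixed set of a subtorus of
$T_G$. Its metric and symplectic normal spaces both equal the sum of the
nontrivial weight spaces of that subtorus. The averaged metric is thus
adapted.

We obtain a global adapted metric, equal to the K\"ahler metric near
$\Sigma$. For real $\lambda$ we average it under $\conj$. Write
$\omega(\cdot,\cdot)=\langle S\cdot,\cdot\rangle$ in this metric. The
operator $S$ preserves $TY$ and $(TY)^\omega$, and hence so does the
compatible structure $J=S(-S^2)^{-1/2}$. It equals $J_0$ near $\Sigma$. In
the real case $\conj$ is an isometry reversing $\omega$, so it reverses
$J$.
\end{proof}

\begin{Exam}\label{thyp}
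Let $k=1$, and let $\Delta=Q$ be $d$ times the standard $n$-simplex, so
that $X=\C P^n$. Take any lattice triangulation, with the vertex sets of
its simplices as cells, and let $\lambda_a=\pm1$. These data are
non-degenerate. The $w_a$ are barycentric coordinates, and the real
patchwork is the T-hypersurface of combinatorial patchworking. Thus
\emph{every T-hypersurface of degree $d$ in $\R P^n$ is isotopic to the
real part of a smooth real pseudoholomorphic hypersurface of degree $d$}.
On a simplex one has
$\langle\Gamma^{-1}\alpha_t,\alpha_t\rangle=\sum w_at_a^2-(\sum w_at_a)^2$.
Adding this for $t=t(p,1)$ and $t=t(p,\imu)$ gives the identity
$\{\Re f,\Im f\}=1$ of the introduction.
\end{Exam}

\section{Comparison with algebraic complete intersections}\label{s4}

In this section coefficients are non-degenerate. A \emph{symplectic
isotopy} means a smooth isotopy through symplectic submanifolds. It is not
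required to respect conjugation.

\subsection{Refinements}

For $\nu\in\R^A$ and $u\in\R^n$, let $B^{\nu,u}\subset B$ consist of the
points minimizing $\nu_a+\langle u,m_a\rangle$ within their block of $B$.
For fixed $B$ these sets form the convex subdivision of $\Delta_B$ induced
by $\nu$. As $B$ runs through $\cS$ they form a mixed subdivision
$\cS_\nu$, which we call a \emph{cellwise convex refinement} of $\cS$; see
\cite{DRS}.

\begin{Prop}\label{invariance}
For fixed $A$ and $Q$, the symplectic isotopy class of the submanifold $Z$
constructed in Section~\ref{s3} depends only on the subdivision. It is the
same for $\cS$ and $\cS_\nu$.
\end{Prop}

\begin{proof}
For $h\in\R_{>0}^A$, replace $e^{\langle m_a,\xi\rangle}$ by
$h_ae^{\langle m_a,\xi\rangle}$ in \eqref{weights}. Denote the resulting
weights by $w^{\cS,h}$. Sections~\ref{s1}--\ref{s3} apply to them with the
same $L$ and $\kappa$. The pieces now have coefficients $h_a\lambda_a$.

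Consider all pairs $(w,\lambda)$ obtained in this way, for all
subdivisions, with the uniform topology on $w$. The maps $f$ and $V$ depend
continuously on the pair. So non-degeneracy is an open condition by
Lemma~\ref{rank}, and the bound on $\eps$ in Proposition~\ref{symplectic}
is locally uniform. Since the $\eps$-approximations form a convex set, each
non-degenerate pair determines one symplectic isotopy class. If $w'$ is
close to $w$, then an $\eps$-approximation of $w'$ is a
$2\eps$-approximation of $w$. The class is therefore a locally constant
function of the pair.

For $y\in\Delta_B^\circ$, Lagrange's rule shows that $\rho^{\cS,h}(y)$ is
the unique minimizer of $\sum p_a\log(p_a/h_a)$ on the polytope
\[
 \Bigl\{p\in\R_{\ge0}^B:\ \sum_{a\in B_i}p_a=1\text{ for all }i,\
 \sum_ap_am_a=y\Bigr\}.
\]
It is thus continuous in $h$, and uniformly so in $y$ by
Lemma~\ref{lipschitz}. For fixed $\cS$, the non-degenerate coefficients
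form an open set, which contains a nonempty Zariski open set by Bertini's
theorem. This set is connected. Hence the class does not depend on $h$ or
$\lambda$.

Now take $h_a=e^{-R\nu_a}$ and let $R\to\infty$. Every limit point of the
minimizers minimizes $\sum\nu_ap_a$, and minimizes $\sum p_a\log p_a$
among such points. The first condition says that $p$ is supported on the
cell $B'\in\cS_\nu$ with $y\in\Delta_{B'}^\circ$. The second then gives
$p=\rho^{\cS_\nu,1}(y)$. So $w^{\cS,h}\to w^{\cS_\nu,1}$ pointwise, and
uniformly by Lemma~\ref{lipschitz}. Local constancy concludes the proof.
\end{proof}

\subsection{The algebraic isotopy class}

Call $\cS$ \emph{accessible} if a finite chain of cellwise convex
refinements and their inverses joins it to the trivial subdivision
$\{A^u:u\in\R^n\}$. Convex subdivisions are accessible. Two triangulations
differing by a flip are cellwise convex refinements of a common
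subdivision \cite{DRS}. So every triangulation joined by flips to a convex
one is accessible.

\begin{The}\label{comparison}
Suppose that $Q=\Delta$ is Delzant, and that each $A_i$ is the set of
lattice points of a lattice polytope with the same normal fan as $\Delta$.
If $\cS$ is accessible, then $Z$ is symplectically isotopic to a smooth
algebraic complete intersection of sections of $L_1,\dots,L_k$.
\end{The}

\begin{proof}
By Proposition~\ref{invariance} we may assume that $\cS$ is trivial.
Identify $X$ with the projective toric variety of $\Delta$ by
$x=\mu_A(2\Log z)$ and $\theta=\Arg z$. Then $\omega$ is a K\"ahler form,
a sum of pulled-back Fubini--Study forms. Let $\sigma_a$ be the monomial
section of $L_{i(a)}$, with the Fubini--Study norm. We have
\[
 w_a=|\sigma_a|^2,\qquad f_i=\sum_{a\in A_i}\lambda_a|\sigma_a|\sigma_a .
\]
Thus $w$ is smooth on $Q$, and $f$ is a section of class $C^1$.

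Choose a smooth function $\beta$ with $0\le\beta'\le2$, vanishing near $0$,
and with $\beta(s)=s$ for $s\ge1$. By Lemma~\ref{monotone}, the functions
$\tilde w_a=\delta\beta(w_a/\delta)$ form an $\eps$-approximation for small
$\delta$. In unitary frames, $\tilde f-f$ is a combination of terms
$\delta\,\phi(\sigma_a/\sqrt\delta)$, where $\phi$ is of class $C^1$ and
has compact support. Hence $\tilde f\to f$ in $C^1$. At any given point,
$f$ and $\tilde f$ have the same $1$-jet for small $\delta$. So by
Proposition~\ref{symplectic}, $f$ is transverse to zero with symplectic
zero set. This condition is $C^1$-open, and $C^1$ paths of sections can be
smoothed. It therefore suffices to join $f$ to a holomorphic section by a
$C^1$-continuous path of such sections.

Put $x^0=\mu_A(0)$ and $x^t=(1-t)x+tx^0$, and define
\[
 f^t_i=\sum_{a\in A_i}\lambda_a\sqrt{w_a(x^t)}\;\sigma_a,\qquad0\le t\le1 .
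\]
Then $f^0=f$ and $f^1$ is holomorphic. In a vertex chart, with
$x_j=|\zeta_j|^2/2$, each $\sigma_a$ is a monomial in $\zeta$ times a
positive smooth function of $x$. Each term of $f^t$ is therefore a smooth
function times a monomial in
\[
 \zeta_j\sqrt{(1-t)|\zeta_j|^2+2tx^0_j}\,.
\]
These functions and their first derivatives in $\zeta$ are jointly
continuous in $(\zeta,t)$. So the path is $C^1$-continuous.

Let $t>0$ and put $\xi^t=\frac12\mu_A^{-1}(x^t)$. This is a smooth function
on $Q$, whose Jacobian $H$ is symmetric and positive semidefinite. The
zeros of $f^t$ are the points $q$ with $e^{\xi^t(q)}\cdot q\in Y$, where
$Y=\{F^A=0\}\subset X$. By non-degeneracy $Y$ is a smooth complete
intersection \cite{Khovanskii}.

Fix such a zero $p$. Let $g$ be a regular local holomorphic equation of
$e^{-\xi^t(p)}\cdot Y$, with covectors $\ell_c$. Let $W_1,\dots,W_n$
generate the action of $\R_{>0}^n$. After a complex linear change of the
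target, the covectors of $f^t$ at $p$ are
\[
 \ell'_c=\ell_c+\sum_{j,l}H_{jl}\,\ell_c(W_j)\,dx_l .
\]
Write $I$ for the complex structure. We have $\pi(dx_j,dx_l)=0$ and
$\pi(dx_l,\ell)=\ell(IW_l)$. Also $\ell_{\imu c}\circ I=\ell_c$ and
$\ell_c\circ I=-\ell_{\imu c}$. Hence
\[
 \pi(\ell'_c,\ell'_{\imu c})=\pi(\ell_c,\ell_{\imu c})
 +\sum_{j,l}H_{jl}\bigl(\ell_c(W_j)\ell_c(W_l)
 +\ell_{\imu c}(W_j)\ell_{\imu c}(W_l)\bigr)>0
\]
for $c\ne0$. Lemma~\ref{poisson} completes the proof.
\end{proof}

\begin{Cor}\label{lagrangian}
Consider a T-hypersurface of degree $d$ in $\R P^n$ whose triangulation is
accessible. It is homeomorphic to the fixed locus of an antisymplectic
involution of a smooth complex hypersurface of degree $d$ in $\C P^n$. If
$n\ge4$ and $d\le n$, then no component of this fixed locus carries a
metric of negative sectional curvature.
\end{Cor}

\begin{proof}
By Theorem~\ref{comparison} and Moser's theorem, $Z$ is symplectomorphic
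to a smooth algebraic hypersurface. Transport $\conj|_Z$ by this
symplectomorphism. For $d\le n$ the hypersurface is uniruled. The theorem
of Viterbo and Eliashberg \cite[\S1.7]{EGH} states that a uniruled
projective manifold of complex dimension at least three contains no closed
Lagrangian submanifold admitting a metric of negative sectional curvature.
\end{proof}

Theorem~\ref{main} holds for all subdivisions, whereas
Theorem~\ref{comparison} needs accessibility. Santos constructed point
configurations whose triangulations are not all connected by flips; see
\cite[Chapter 7]{DRS}. This leaves the following question.

\begin{Qst}
Is there a subdivision for which the symplectic submanifold $Z$ is not
symplectically isotopic to an algebraic one?
\end{Qst}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M. Abouzaid, \emph{Homogeneous coordinate rings and
mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).

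\bibitem{BT} A. Ben-Tal and M. Teboulle, \emph{A geometric property of the
least squares solution of linear equations}, Linear Algebra Appl. 139
(1990).

\bibitem{BB} B. Bertrand and E. Brugall\'e, \emph{A non-algebraic
patchwork}, Math. Z. 259 (2008).

\bibitem{Bihan} F. Bihan, \emph{Viro method for the construction of real
complete intersections}, Adv. Math. 169 (2002).

\bibitem{BLR} E. Brugall\'e, L. L\'opez de Medrano and J. Rau,
\emph{Combinatorial patchworking: back from tropical geometry},
arXiv:2209.14043.

\bibitem{DRS} J. A. De Loera, J. Rambau and F. Santos,
\emph{Triangulations: Structures for Algorithms and Applications},
Springer, 2010.

\bibitem{EGH} Y. Eliashberg, A. Givental and H. Hofer, \emph{Introduction
to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).

\bibitem{Fulton} W. Fulton, \emph{Introduction to Toric Varieties},
Princeton University Press, 1993.

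\bibitem{IS02} I. Itenberg and E. Shustin, \emph{Combinatorial patchworking
of real pseudo-holomorphic curves}, Turkish J. Math. 26 (2002).

\bibitem{IS03} I. Itenberg and E. Shustin, \emph{Viro theorem and topology
of real and complex combinatorial hypersurfaces}, Israel J. Math. 133
(2003).

\bibitem{Khovanskii} A. G. Khovanskii, \emph{Newton polyhedra and toroidal
varieties}, Funct. Anal. Appl. 11 (1977).

\bibitem{Mikhalkin} G. Mikhalkin, \emph{Decomposition into pairs-of-pants
for complex algebraic hypersurfaces}, Topology 43 (2004).

\bibitem{RS} I. Rabelo and J. Seade, \emph{Non-degenerate mixed maps and
contact structures}, arXiv preprint, 2025.

\bibitem{Stewart} G. W. Stewart, \emph{On scaled projections and
pseudoinverses}, Linear Algebra Appl. 112 (1989).

\bibitem{Sturmfels} B. Sturmfels, \emph{Viro's theorem for complete
intersections}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 21 (1994).

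\bibitem{Viro} O. Viro, \emph{Patchworking real algebraic varieties},
arXiv:math/0611382.

\bibitem{Whitehead} J. H. C. Whitehead, \emph{Manifolds with transverse
fields in Euclidean space}, Ann. of Math. 73 (1961).

\end{thebibliography}

\end{document}
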